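\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\Hac}{H_{\rm ac}}
\newcommand{\Leb}{{\rm Leb}}
\newcommand{\bfu}{\boldsymbol{u}}

\begin{document}
\title{On pairwise independent joinings\\ and countable Lebesgue spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
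\maketitle

\begin{abstract}
We prove that if three automorphisms have a pairwise independent joining other than the product measure, then each weakly mixing one among them has a Lebesgue component of infinite multiplicity. This extends Host's theorem from singular spectrum to every spectral type for which its conclusion can hold. In particular, it answers the question of del Junco and Rudolph for all automorphisms of finite spectral multiplicity. On the way, we show that every weakly mixing automorphism is a relatively mixing extension of a factor for which pairwise independence implies independence. We give applications to disjointness, to non-ergodic systems and to sequences orthogonal to uniquely ergodic systems.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and notation}

An \emph{automorphism} is an invertible measure-preserving map $T$ of a standard Borel probability space $(X,\cb_X,\mu)$. We write $Tf:=f\circ T$, and $L^2_0(X)$ for the space of functions of mean zero. Factors are identified with invariant sub-sigma-algebras, and $\ci_T$ is the factor of invariant sets. The extension $T\to T|_{\ca}$ is \emph{relatively mixing} if
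\[
\big\|\EE[a\cdot T^nb\,|\,\ca]\big\|_2\to0\quad(n\to\infty)
\]
for all bounded $a,b$ with $\EE[a\,|\,\ca]=0$. Over the trivial factor, this is mixing.

A \emph{joining} of a family of automorphisms is an invariant measure for their Cartesian product which has the given marginals. Two automorphisms are \emph{disjoint} \cite{Fu}, written $T\perp R$, if the product measure is their only joining. A joining $\rho$ of $T$ with an automorphism $U$ of a space $V$ is encoded by the intertwining Markov operator
\[
\Phi_\rho:L^2(V)\to L^2(X),\qquad \Phi_\rho F:=\EE_\rho[F\,|\,X],
\]
see \cite[Chapter 6]{Gl}. A class of automorphisms is \emph{characteristic} if it is stable under factors and countable joinings.

Let $\T:=\mathbb R/\Z$, with Lebesgue measure $\Leb$. We denote by $\Hac(T)$ the space of functions in $L^2(X)$ whose spectral measure is absolutely continuous. We say that $T$ has \emph{singular spectrum} if $\Hac(T)=\{0\}$. It has a \emph{countable Lebesgue component} if there are $f_1,f_2,\ldots$ such that the family $(T^kf_i)_{k\in\Z,\,i\ge1}$ is orthonormal.

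\subsection{The problem and its motivation}

G\'orska, Lema\'nczyk and de la Rue \cite{GLR} described the bounded sequences orthogonal to all uniquely ergodic systems. Their basic ergodic result is that an automorphism is disjoint from all ergodic ones exactly when almost all \emph{pairs} of its ergodic components are disjoint. Characteristic classes involve joinings of many systems at once, so one then needs to know whether information about pairs suffices. In \cite{BGR} and \cite{ADKL}, this step is carried out for systems with minimal self-joinings. In general, it is one of the oldest problems about joinings.

A joining is \emph{pairwise independent} if its projection on any two coordinates is the product measure. We say that $T$ has the \emph{PID property} if, for all automorphisms $R$ and $S$, the only pairwise independent joining of $T$, $R$ and $S$ is the product measure.\footnote{The definition in \cite{JR} uses self-joinings of all orders. For weakly mixing $T$ the two definitions agree, by Lemma~\ref{l:box} and the induction in the proof of Corollary~C; see also \cite{Ki}, \cite{Ry94}.} Ergodic automorphisms with a non-trivial eigenvalue or with positive entropy do not have this property. Del Junco and Rudolph \cite{JR} asked whether every weakly mixing automorphism of zero entropy has it.

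The main general result is due to Host \cite{Ho}: weakly mixing automorphisms with singular spectrum have the PID property. Ryzhikov \cite{Ry93} treated mixing automorphisms of finite rank. Janvresse and de la Rue \cite{JdR} treated joinings in which one finite-valued process is a coordinatewise function of the other two. The survey \cite{Ry24} describes further cases. Recently, Rokhlin's multiple mixing problem was solved in \cite{OAI}. That theorem excludes, for mixing automorphisms, those non-product pairwise independent joinings which are limits of off-diagonal ones.

Host's argument gives no information on the absolutely continuous part of the spectrum. This part can be non-zero and of finite multiplicity \cite{Ag}. Moreover, for many systems a bound on the multiplicity is easy, while singularity is unknown. Lebesgue spectrum of finite multiplicity is also the case that the joining methods for positive local rank left open \cite[Theorem~5.1]{Ry24}. We determine exactly which spectra force the PID property.

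\subsection{Main results}

\noindent
{\bf Theorem~A.} {\em Let $T$ be weakly mixing. The following are equivalent:\\
(i) $T$ has no countable Lebesgue component.\\
(ii) Every automorphism spectrally isomorphic to $T$ has the PID property.}

(See Section~\ref{ss:A}.)

\vspace{2ex}

Condition (i) only asks that the multiplicity of the absolutely continuous part be finite on some set of positive Lebesgue measure. It holds whenever the spectral multiplicity is finite. It therefore holds for all automorphisms of finite rank or of positive local rank (see \cite{Fe}).

The second theorem needs no spectral assumption. Let ${\rm SING}$ be the smallest characteristic class containing all automorphisms with singular spectrum. Its members are the factors of countable joinings of such automorphisms.

\vspace{2ex}

\noindent
{\bf Theorem~B.} {\em Every weakly mixing automorphism $T$ has a factor $\ca$ with the PID property such that:\\
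(i) the extension $T\to T|_{\ca}$ is relatively mixing;\\
(ii) $\ca$ contains every factor of $T$ which belongs to ${\rm SING}$.}

(See Section~\ref{s:B}.)

\vspace{2ex}

Thus all weakly mixing members of ${\rm SING}$ have the PID property. A weakly mixing automorphism which is not mixing has a non-trivial factor with the PID property, and if it is prime, it has the property itself.

These theorems do not settle the question of del Junco and Rudolph in full. They show that a counterexample must be spectrally isomorphic to an automorphism of positive entropy. It must also be a proper relatively mixing extension of a (possibly trivial) automorphism with the PID property.

\subsection{Applications}

Denote by $\mathcal H$ the class of weakly mixing automorphisms with no countable Lebesgue component.

\vspace{2ex}

\noindent
{\bf Corollary~C.} {\em Let $T\in\mathcal H$.\\
(i) If $T\perp R$ and $T\perp S$, then $T\perp R\times S$.\\
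(ii) If all but at most two of $T_1,\ldots,T_r$ belong to $\mathcal H$, then their only pairwise independent joining is the product measure. If they are also pairwise disjoint, they have no other joining at all.\\
(iii) Assume that for all $a\neq b$ we have $T^{n_a(j)-n_b(j)}\to0$ weakly on $L^2_0(X)$ as $j\to\infty$. Then, for all measurable $A_1,\ldots,A_r$,
\[
\mu\big(T^{-n_1(j)}A_1\cap\ldots\cap T^{-n_r(j)}A_r\big)\to\mu(A_1)\cdots\mu(A_r).
\]}

Part (iii) answers, within $\mathcal H$, the weakly mixing form of Rokhlin's problem stated in \cite[Section~1]{Ry24}. In the next result $T$ need not be ergodic, and the hypothesis concerns only its components.

\vspace{2ex}

\noindent
{\bf Corollary~D.} {\em Assume that almost all ergodic components of $T$ belong to $\mathcal H$. Let $\la$ be a pairwise independent joining of $T$, $R$ and $S$ on $X\times Y\times Z$. If $f\in L^2(X)$ and $\EE[f\,|\,\ci_T]=0$, then $\EE_\la[f\,|\,Y\times Z]=0$.}

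\vspace{2ex}

Let $\D$ be the closed unit disc. A \emph{Furstenberg system} of $\bfu:\N\to\D$ is the shift on $\D^{\Z}$, equipped with a limit point of the empirical measures of $\bfu$. Let $\pi_0$ be the zero coordinate. As in \cite{GLR}, we write $\|\bfu\|_{u^1}=0$ if, in each Furstenberg system, $\pi_0$ is orthogonal to the invariant functions.

\vspace{2ex}

\noindent
{\bf Corollary~E.} {\em Let $\|\bfu\|_{u^1}=0$. Assume that in each Furstenberg system of $\bfu$, almost all ergodic components belong to $\mathcal H$ and almost all pairs of them are disjoint. Let $(Y,R)$ and $(Z,S)$ be uniquely ergodic topological systems. If $(y,z)$ is quasi-generic along $(N_k)$ for the product of their invariant measures, then
\[
\frac1{N_k}\sum_{n\le N_k}\bfu(n)F(R^ny,S^nz)\to0\quad\text{for all }F\in C(Y\times Z).
\]}

The product measure is not assumed to be ergodic here.

(The three corollaries are proved in Section~\ref{ss:cor}.)

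\subsection{Auxiliary results and sources}

The proof of Theorem~A has two cases. If $T$ is not mixing, Theorem~B provides a non-trivial factor with the PID property. Multiplication by functions from this factor then produces infinite multiplicity (Section~\ref{s:nonmix}). If $T$ is mixing, we use products of distant translates instead (Section~\ref{s:mix}). To locate their spectrum we need a uniform version of Host's theorem, Proposition~\ref{p:ui}, which is proved in Section~\ref{s:ui}.

We rely on two substantial outside results: Host's theorem, and the theorem of the preprint \cite{OAI}. The latter is used only in Section~\ref{s:mix}. Theorem~B, and Theorem~A for non-mixing $T$, do not depend on it.

Some of the ideas have earlier sources. The reduction to self-joinings of order four goes back to \cite{JR}, \cite{Ki} and \cite{Ry94}. The induction in Section~\ref{s:B} is modelled on Parreau's construction of a factor disjoint from all mixing systems; see \cite{LPR}, \cite{FMZ}. For positive local rank, Ryzhikov related pairwise independent joinings to the presence of many large triple correlations; see \cite[Section~5]{Ry24}. Section~\ref{s:mix} is a spectral counterpart of that relation.

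\section{Preparatory material}

\subsection{Spectral measures and multiplicity}

For a unitary operator $U$, define the complex measure $\sigma_{f,g}$ on $\T$ by
\[
\widehat\sigma_{f,g}(k):=\int_\T e^{2\pi ik\theta}\,d\sigma_{f,g}(\theta)=\langle U^kf,g\rangle,
\]
and put $\sigma_f:=\sigma_{f,f}$. We have
\begin{equation}\label{e:cs}
|\sigma_{f,g}|(B)\le\sigma_f(B)^{1/2}\sigma_g(B)^{1/2}.
\end{equation}
If $\Phi$ is a contraction intertwining two unitary operators, then $\sigma_{\Phi f}\le\sigma_f$. If $\sigma_F\le\Leb$, then \eqref{e:cs} and Parseval's identity give
\begin{equation}\label{e:bessel}
\sum_{k\in\Z}|\langle H,U^kF\rangle|^2\le\|H\|^2\quad\text{for all }H.
\end{equation}
Vectors with bounded spectral density are dense in $\Hac(U)$.

\begin{Lemma}\label{l:mult}
Assume that $T$ has no countable Lebesgue component. Then there are a set $E\subset\T$ with $\Leb(E)>0$, an integer $d\ge0$ and $\xi_1,\ldots,\xi_d\in\Hac(T)$ such that, for all $g\in\Hac(T)$,
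\begin{equation}\label{e:fibre}
\frac{d\sigma_g}{d\theta}=\sum_{i=1}^d\Big|\frac{d\sigma_{g,\xi_i}}{d\theta}\Big|^2\quad\text{a.e.\ on }E,
\end{equation}
and
\begin{equation}\label{e:trace}
\sigma_g(E)=\sum_{i=1}^d\sum_{k\in\Z}|\langle T^kg,\xi_i\rangle|^2.
\end{equation}
\end{Lemma}

\begin{proof}
Write $\Hac(T)=\int^\oplus H_\theta\,d\theta$, with $T$ acting as multiplication by $e^{2\pi i\theta}$. By assumption, $\dim H_\theta$ takes some finite value $d$ on a set $E$ of positive measure. Let $\xi_1(\theta),\ldots,\xi_d(\theta)$ be a measurable orthonormal basis of $H_\theta$ for $\theta\in E$, and let $\xi_i(\theta):=0$ off $E$. The density of $\sigma_{g,\xi_i}$ is $\langle g(\theta),\xi_i(\theta)\rangle$. This gives \eqref{e:fibre}, and \eqref{e:trace} follows from Parseval's identity.
\end{proof}

We will twice use the following fact. Let $\sigma\ne0$ be a finite positive absolutely continuous measure and let $\Leb(E)>0$. The function $\alpha\mapsto\sigma(E-\alpha)$ is continuous and has positive integral. So it is positive on a non-empty open arc $I$ with $0\notin I$. For every finite positive measure $\sigma'$ we then have
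\begin{equation}\label{e:arc}
(\sigma*\sigma')(E)=0\ \Longrightarrow\ \sigma'(I)=0.
\end{equation}

\subsection{Ergodic joinings have no spectral gap}

Let $\rho$ be a joining of $T$ and $U$. For $f\in L^2(X)$ and $F\in L^2(V)$, let $\pi_{f,F}$ be the complex measure on $\T$ given by
\[
\widehat\pi_{f,F}(k)=\int T^kf\ot F\,d\rho,\qquad\text{that is,}\qquad \pi_{f,F}=\sigma_{f,\Phi_\rho\overline F}.
\]
Then $\pi_{f,F}\ll\sigma_f$, and the total variation of $\pi_{f,F}$ is at most $\|f\|_2\|F\|_2$. If $P(\theta)=\sum p_ke^{2\pi ik\theta}$ is a trigonometric polynomial and $P(T):=\sum p_kT^k$, then $\pi_{P(T)f,F}=P\cdot\pi_{f,F}$. Consequently,
\begin{equation}\label{e:abs}
|\pi_{f,F}|\text{ is a limit in total variation of measures }\pi_{P(T)f,F}.
\end{equation}

\begin{Lemma}\label{l:gap}
Let $\rho$ be an ergodic joining of $T$ and $U$.\\
(i) For bounded $f_1,f_2,F_1,F_2$ we have, in the weak$^*$ topology,
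\[
\frac1N\sum_{n\le N}\pi_{f_1\cdot T^nf_2,\;F_1\cdot U^nF_2}\to\pi_{f_1,F_1}*\pi_{f_2,F_2}.
\]
(ii) Assume that $T$ is weakly mixing and $\rho$ is not the product measure. Then the union of the supports of the measures $\pi_{f,F}$, with $f$ and $F$ bounded, is dense in $\T$.
\end{Lemma}

\begin{proof}
(i) The measures are bounded in total variation. The $k$-th Fourier coefficient of the $n$-th term equals
\[
\int (T^kf_1\ot F_1)\cdot(T\times U)^n(T^kf_2\ot F_2)\,d\rho,
\]
so the claim follows from the ergodic theorem.

(ii) Let $C$ be the closure of the union of the supports, and let $\pi_1,\pi_2$ be two of the measures. By (i), $\pi_1*\pi_2$ is carried by $C$. By \eqref{e:abs}, so is $|\pi_1|*|\pi_2|$. The support of this measure is the sum of the supports of $\pi_1$ and $\pi_2$. Hence $C+C\subset C$, and $C$ is a closed subgroup of $\T$.

As $\rho$ is not the product measure, $\pi_{f,F}\ne0$ for some $f$ of mean zero. This measure is continuous, so $C$ is infinite. Thus $C=\T$.
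\end{proof}

\subsection{Host's theorem}\label{ss:host}

By a \emph{triangle over $T$} we mean a pairwise independent joining $\la$ of $T$ with two automorphisms $R$ and $S$, acting on $(Y,\nu)$ and $(Z,\kappa)$. We also regard $\la$ as a joining of $T$ with $U:=R\times S$ acting on $V:=(Y\times Z,\nu\ot\kappa)$. Let
\[
\Pi:=\{(\theta,\phi,\psi)\in\T^3:\theta+\phi+\psi=0\}.
\]
Any two of the three coordinates identify $\Pi$ with $\T^2$.

Take $f\in L^2(X)$, $v\in L^2(Y)$ and $w\in L^2(Z)$. The commuting unitary operators $R\ot{\rm Id}$ and ${\rm Id}\ot S$ associate a complex spectral measure $\tau$, in the variables $(\phi,\psi)$, to the pair of vectors $v\ot w$ and $\Phi_\la^*\overline f$. We view $\tau$ as a measure on $\Pi$. Since $\la$ is invariant,
\begin{equation}\label{e:tau}
\int_\Pi e^{2\pi i(a\theta+b\phi+c\psi)}\,d\tau=\int T^af\ot R^bv\ot S^cw\,d\la\qquad(a,b,c\in\Z).
\end{equation}
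In particular, the $\theta$-marginal of $\tau$ is $\pi_{f,v\ot w}$.

The analogue of \eqref{e:cs} gives $|\tau|(A)\le\|f\|_2\,(\sigma_v\ot\sigma_w)(A)^{1/2}$. Replacing $f$ by its spectral projection to a Borel set $P\subset\T$ multiplies $\tau$ by $1_P(\theta)$; this follows from \eqref{e:tau} by approximating $1_P$ with trigonometric polynomials. Therefore
\begin{equation}\label{e:three}
|\tau|(A)\le\sigma_f(P)^{1/2}\,(\sigma_v\ot\sigma_w)(A)^{1/2}\quad\text{for }A\subset\{\theta\in P\}.
\end{equation}
As \eqref{e:tau} is symmetric, \eqref{e:three} remains true when the three systems are permuted.

\begin{Th}[Host \cite{Ho}; see also {\cite[Section 4]{Ry24}}]\label{t:host}
Let $\tau$ be a finite complex measure on $\Pi$. Assume that each of its three two-dimensional projections is absolutely continuous with respect to a product measure. Then each one-dimensional marginal of $\tau$ is the sum of a discrete measure and an absolutely continuous one.
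\end{Th}

If $\sigma_f$ is continuous and singular, it follows that $\pi_{f,v\ot w}=0$. Constant $f$ are covered by pairwise independence. So, for every triangle $\la$ over a weakly mixing $T$,
\begin{equation}\label{e:host}
\Phi_\la\big(L^2_0(V)\big)\subset\Hac(T).
\end{equation}
The same holds in the coordinates $Y$ and $Z$ when $R$ and $S$ are weakly mixing.

We need the absolute continuity to be uniform over certain families of functions.

\begin{Prop}\label{p:ui}
For each $\delta>0$ there is $\vep>0$ such that for each $N\ge1$ there is $\eta>0$ with the following property.

Let $\la$ be a pairwise independent joining of weakly mixing $T,R,S$. Let $f\in L^2(X)$, $v\in L^2_0(Y)$ and $w\in L^2_0(Z)$ have norm at most $1$. Assume that $\sigma_v\le\sigma$, where $\sigma(\T)\le1$ and $|\widehat\sigma(k)|>\vep$ for at most $N$ integers $k$. Then
\[
|\pi_{f,v\ot w}|(B)\le\delta\quad\text{whenever }\Leb(B)\le\eta.
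\]
\end{Prop}

The proof is given in Section~\ref{s:ui}.

\subsection{Reduction to self-joinings}

\begin{Lemma}\label{l:box}
Let $\la$ be a triangle over an automorphism $T$. There is a self-joining $Q$ of $T$ of order four such that:\\
(a) any three coordinates are independent under $Q$;\\
(b) $\int f^{\ot4}\,dQ>0$ for every bounded real $f$ with $\EE_\la[f\,|\,Y\times Z]\ne0$.

If $T$ is weakly mixing and does not have the PID property, then there is an ergodic non-product triangle over $T$ with $R=T$ and $S=T\times T$.
\end{Lemma}

\begin{proof}
Let $\la_{y,z}$ be the conditional law of $x$ given $(y,z)$, and put
\[
Q:=\int\la_{y,z}\ot\la_{y',z}\ot\la_{y,z'}\ot\la_{y',z'}\;d\nu(y)\,d\nu(y')\,d\kappa(z)\,d\kappa(z').
\]
This measure is invariant. By pairwise independence, integrating $\la_{y,z}$ in either variable gives $\mu$. If we drop the last coordinate and integrate first in $y'$ and $z'$, we obtain $\mu^{\ot3}$. By symmetry, (a) holds.

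With $K:=\EE_\la[f\,|\,Y\times Z]$ we have
\[
\int f^{\ot4}\,dQ=\int\Big(\int K(y,z)K(y',z)\,d\kappa(z)\Big)^2d\nu(y)\,d\nu(y').
\]
This is the squared Hilbert--Schmidt norm of $KK^*$, where $K$ is regarded as an integral operator. So (b) holds.

Finally, let $T$ be weakly mixing and let $\la$ be a non-product triangle. Applying (b) to a function of mean zero, we get $Q\ne\mu^{\ot4}$. Since $\mu^{\ot3}$ is ergodic, almost every ergodic component of $Q$ satisfies (a). Take one which differs from $\mu^{\ot4}$, and group its last two coordinates.
\end{proof}

\subsection{Multiple mixing}

\begin{Th}[\cite{OAI}]\label{t:rokhlin}
Every mixing automorphism is mixing of all orders. That is, for bounded $h_0,\ldots,h_r$ we have $\int\prod_iT^{n_i}h_i\,d\mu\to\prod_i\int h_i\,d\mu$ as $\min_{i\ne j}|n_i-n_j|\to\infty$.
\end{Th}

\begin{Lemma}\label{l:isolated}
Let $T$ be mixing, and let $h_0,\ldots,h_r$ be bounded with $\int h_0\,d\mu=0$. For each $\vep>0$ there is an integer $L$ such that
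\[
\Big|\int\prod_{i=0}^rT^{n_i}h_i\,d\mu\Big|\le\vep\quad\text{whenever }|n_0-n_i|\ge L\text{ for all }i\ge1.
\]
\end{Lemma}

\begin{proof}
Otherwise, take a sequence of counterexamples with $L\to\infty$. Along a subsequence, each difference $n_i-n_j$ is constant or tends to $\pm\infty$. Group the indices with constant differences, and apply Theorem~\ref{t:rokhlin} to the products over the groups. The index $0$ forms a group by itself, so the limit is zero. This is a contradiction.
\end{proof}

\section{Factors with the PID property}\label{s:B}

\subsection{Enlarging an independent factor}

In this subsection $T$ is any automorphism. We say that a joining $\rho$ of $T$ and $U$ is \emph{of Lebesgue type} if $\Phi_\rho(L^2_0(V))\subset\Hac(T)$. By \eqref{e:host}, triangles over a weakly mixing automorphism are of this type. For such $\rho$, the image of the singular part of $F\in L^2_0(V)$ is both singular and absolutely continuous, hence zero. Thus
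\begin{equation}\label{e:acpart}
\Phi_\rho F=\Phi_\rho F_{\rm ac},
\end{equation}
where $F_{\rm ac}$ is the projection of $F$ to $\Hac(U)$.

For a factor $\ca$ of $T$, put
\[
\cl(\ca):=\Big\{h\in\Hac(T):\ \lim_{k\to\infty}\big\|\EE[h\cdot T^kb\,|\,\ca]\big\|_2=0\text{ for all bounded }b\Big\}.
\]
This space is stable under complex conjugation. Call a Markov operator $J:L^2(W)\to L^2(X)$, intertwining some automorphism with $T$, \emph{admissible} for $\ca$ if its range is orthogonal to $\cl(\ca)$. Let $\ca^+$ be the factor generated by $\ca$ and the ranges of all admissible operators.

\begin{Prop}\label{p:plus}
Let $\rho$ be a joining of $T$ and $U$ of Lebesgue type. If $\ca$ is independent of $V$ under $\rho$, then so is $\ca^+$.
\end{Prop}

\begin{proof}
Let $J_i:L^2(W_i)\to L^2(X)$, $1\le i\le r$, be admissible; repetitions are allowed. We work in the relatively independent product over $X$ of $\rho$ and the $r$ joinings given by the $J_i$. For $0\le s\le r$, put
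\[
\cw_s:=\ca\vee\cb_{W_1}\vee\ldots\vee\cb_{W_s}.
\]
Consider the products $H=c\,b_1\cdots b_s$, with $c\in L^\infty(\ca)$ and $b_i\in L^\infty(W_i)$. They span a dense subspace of $L^2(\cw_s)$. For $F\in L^2_0(V)$,
\begin{equation}\label{e:h}
h:=\EE[HF\,|\,X]=c\cdot J_1b_1\cdots J_sb_s\cdot\Phi_\rho F.
\end{equation}

We show by induction that $\cw_s$ is independent of $V$. For $s=0$ this is the assumption. Suppose that it holds for some $s<r$. We first check that $h\in\cl(\ca)$. By \eqref{e:acpart}, we may assume that $F\in\Hac(U)$.

By independence, the spectral measure of $HF$ is $\sigma_H*\sigma_F$, which is absolutely continuous. It dominates $\sigma_h$, so $h\in\Hac(T)$.

Let $b\in L^\infty(X)$. As $\ca$ is contained in both $\cb_X$ and $\cw_s$,
\begin{align*}
\big\|\EE[h\cdot T^kb\,|\,\ca]\big\|_2&=\big\|\EE[HF\cdot T^kb\,|\,\ca]\big\|_2\\
&\le\|H\|_\infty\big\|\EE[F\cdot T^kb\,|\,\cw_s]\big\|_2
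=\|H\|_\infty\big\|\EE[U^{-k}F\cdot b\,|\,\cw_s]\big\|_2.
\end{align*}
By independence again, the operator $G\mapsto\EE[G\,b\,|\,\cw_s]$ on $L^2(V)$ is an integral operator with the bounded kernel $\EE[b\,|\,\cw_s\vee\cb_V]$. So it is compact. Moreover, $U^{-k}F\to0$ weakly by the Riemann--Lebesgue lemma. Hence the last norm tends to zero, and $h\in\cl(\ca)$.

As $J_{s+1}$ is admissible, for every bounded $b_{s+1}$ we obtain
\[
\EE[H\,b_{s+1}F]=\int h\cdot J_{s+1}b_{s+1}\,d\mu=0.
\]
So $\cw_{s+1}$ is independent of $V$, which completes the induction.

Integrating \eqref{e:h} with $s=r$, we get $\int c\cdot J_1b_1\cdots J_rb_r\cdot\Phi_\rho F\,d\mu=0$ for all $F\in L^2_0(V)$. As $r$ and the $J_i$ vary, the functions $c\cdot J_1b_1\cdots J_rb_r$ span a self-adjoint algebra generating $\ca^+$. This algebra is dense in $L^2(\ca^+)$, and the result follows.
\end{proof}

\begin{Lemma}\label{l:limit}
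If $T\to T|_{\ca}$ is not relatively mixing, then $\ca^+\ne\ca$.
\end{Lemma}

\begin{proof}
There are functions $a,b$ bounded by $1$, with $\EE[a\,|\,\ca]=0$, and integers $m_j\to\infty$ such that the functions
\[
c_j:=\overline{\EE[a\cdot T^{m_j}b\,|\,\ca]}
\]
satisfy $\inf_j\|c_j\|_2>0$. Let $W:=\D^\Z\times\D^\Z$ with the shift, and define equivariant maps $\omega_j:X\to W$ by
\[
\omega_j(x):=\Big(\big(c_j(T^nx)\big)_{n\in\Z},\ \big(b(T^{n+m_j}x)\big)_{n\in\Z}\Big).
\]
Along a subsequence, $\varphi\circ\omega_j$ has a weak limit $J\varphi$ in $L^2(X)$ for every $\varphi\in C(W)$. The functional $\varphi\mapsto\int J\varphi\,d\mu$ is a shift-invariant probability measure on $W$. For this measure, $J$ extends to a Markov operator $L^2(W)\to L^2(X)$ intertwining the shift with $T$.

Let $\varphi=\varphi_1\ot\varphi_2$, where $\varphi_1,\varphi_2\in C(\D^\Z)$. Then $\varphi\circ\omega_j=c_j'\cdot T^{m_j}b'$. Here the $c_j'$ are $\ca$-measurable and uniformly bounded, while $b'$ is bounded and does not depend on $j$. For $h\in\cl(\ca)$ we get
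\[
\int h\cdot J\varphi\,d\mu=\lim_j\int c_j'\cdot\EE[h\cdot T^{m_j}b'\,|\,\ca]\,d\mu=0.
\]
Such functions $\varphi$ span a dense subspace, so $J$ is admissible.

Now let $\varphi$ be the product of the two zero coordinates. Then $\int a\cdot J\varphi\,d\mu=\lim_j\|c_j\|_2^2>0$. Since $\EE[a\,|\,\ca]=0$, the function $J\varphi$ is not $\ca$-measurable.
\end{proof}

\subsection{Proof of Theorem B}

The relatively independent extension to $T$ of a triangle over $T|_\ca$ is a triangle over $T$. Hence $\ca$ has the PID property if and only if $\ca$ is independent of $V$ in every triangle over $T$. The trivial factor has this property, and it passes to the factor generated by a chain of factors. By Zorn's lemma, there is a maximal factor $\ca$ with the PID property.

(i) By \eqref{e:host} and Proposition~\ref{p:plus}, $\ca^+$ has the PID property. So $\ca^+=\ca$, and Lemma~\ref{l:limit} shows that $T\to T|_\ca$ is relatively mixing.

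(ii) Let $\cc$ be a factor of $T$ in ${\rm SING}$. It is also a factor of a joining $W$ of countably many systems $W_i$ with singular spectrum. Let $\widetilde T$ be the relatively independent joining of $T$ and $W$ over $\cc$.

Take a triangle $\la$ over $T$. Extend it, relatively independently over $X$, to a joining of $\widetilde T$ and $U$. The Markov operator of this extension is still $\Phi_\la$, so the extension is of Lebesgue type. Now form $\ca^+$ in the system $\widetilde T$. The inclusion of $L^2(W_i)$ has range orthogonal to $\Hac(\widetilde T)$, so it is admissible. Hence $\ca^+$ contains $W$, and therefore $\cc$.

By Proposition~\ref{p:plus}, $\ca\vee\cc$ is independent of $V$ under $\la$. As $\la$ was arbitrary, $\ca\vee\cc$ has the PID property. By maximality, $\cc\subset\ca$. \qed

\section{Automorphisms which are not mixing}\label{s:nonmix}

\begin{Prop}\label{p:nonmix}
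Let $T$ be weakly mixing. Assume that $T$ does not have the PID property, but that some non-trivial factor $\ca$ has it. Then $T$ has a countable Lebesgue component.
\end{Prop}

\begin{proof}
Suppose not, and take $E,\xi_1,\ldots,\xi_d$ from Lemma~\ref{l:mult}. Let $\la$ be a non-product triangle over $T$. By \eqref{e:acpart}, there is $F\in L^2_0(V)$ such that
\[
\sigma_F\le\Leb\qquad\text{and}\qquad g:=\Phi_\la F\ne0.
\]
Fix $b\in L^\infty(\ca)$ with mean zero and $\|b\|_2\le1$. Put
\[
u_n:=T^nb\cdot g=\EE_\la[T^nb\ot F\,|\,X].
\]
Since $\ca$ and $V$ are independent,
\begin{equation}\label{e:bounded}
\sigma_{u_n}\le\sigma_b*\sigma_F\le\Leb.
\end{equation}
We compute the Ces\`aro limit of $\sigma_{u_n}(E)$ in two ways.

First, let $\xi\in L^2(X)$ and $G:=\EE_\la[\xi\,|\,\ca\vee\cb_V]\in L^2(\ca)\ot L^2(V)$. Let $G_k\in L^2(\ca)$ be the scalar product of $G$ with $U^kF$ in the second variable. By \eqref{e:bessel}, $\sum_k\|G_k\|_2^2\le\|\xi\|_2^2$. Moreover,
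\[
\langle T^ku_n,\xi\rangle=\langle T^{k+n}b\ot U^kF,G\rangle=\langle T^{k+n}b,G_k\rangle.
\]
For each $k$, the averages over $n$ of $|\langle T^{k+n}b,G_k\rangle|^2$ tend to zero by weak mixing. They are bounded by $\|G_k\|_2^2$, so we may sum over $k$. Taking $\xi=\xi_1,\ldots,\xi_d$ and using \eqref{e:trace}, we obtain
\begin{equation}\label{e:first}
\frac1N\sum_{n\le N}\sigma_{u_n}(E)\to0.
\end{equation}

Second, the pointwise ergodic theorem and dominated convergence give
\[
\frac1N\sum_{n\le N}\widehat\sigma_{u_n}(k)=\int\Big(\frac1N\sum_{n\le N}T^n(T^kb\cdot\overline b)\Big)\,T^kg\cdot\overline g\,d\mu\to\widehat\sigma_b(k)\,\widehat\sigma_g(k).
\]
So the averages of the $\sigma_{u_n}$ tend to $\sigma_b*\sigma_g$ in the weak$^*$ topology. By \eqref{e:bounded}, they converge on every Borel set. Together with \eqref{e:first}, this gives $(\sigma_b*\sigma_g)(E)=0$.

Apply \eqref{e:arc} with $\sigma=\sigma_g$. We find an open arc $I\not\ni0$, not depending on $b$, such that $\sigma_b(I)=0$. Hence all spectral measures of $T|_\ca$ vanish on $I$. This contradicts Lemma~\ref{l:gap}(ii) for the diagonal self-joining of $T|_\ca$.
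\end{proof}

\section{Mixing automorphisms}\label{s:mix}

\begin{Prop}\label{p:mix}
A mixing automorphism without the PID property has a countable Lebesgue component.
\end{Prop}

Suppose that $T$ is a counterexample. Take $E,\xi_1,\ldots,\xi_d$ from Lemma~\ref{l:mult}. By Lemma~\ref{l:box}, there is an ergodic non-product triangle $\la$ over $T$ with $R=T$ and $S=T\times T$. All three automorphisms are mixing. We keep these data throughout the section.

\subsection{Products of distant translates}

For $i=1,2$, let $f_i,v_i,w_i$ be functions on $X,Y,Z$ bounded by $1$. Assume that $v_i$ and $w_i$ are real and have mean zero. The measures $\pi_i:=\pi_{f_i,v_i\ot w_i}$ are absolutely continuous by \eqref{e:host}. Put
\begin{gather*}
f^{(n)}:=f_1\cdot T^nf_2,\\
v^{(n)}:=v_1\cdot R^nv_2-\int v_1\cdot R^nv_2\,d\nu,\qquad
w^{(n)}:=w_1\cdot S^nw_2-\int w_1\cdot S^nw_2\,d\kappa.
\end{gather*}
These functions have $L^2$-norm at most $1$. Put also
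\[
g_n:=\Phi_\la(v^{(n)}\ot w^{(n)})\in\Hac(T),\qquad\pi^{(n)}:=\pi_{f^{(n)},v^{(n)}\ot w^{(n)}}=\sigma_{f^{(n)},g_n}.
\]
The two subtracted integrals tend to zero by mixing. So Lemma~\ref{l:gap}(i) gives
\begin{equation}\label{e:conv}
\frac1N\sum_{n\le N}\pi^{(n)}\to\pi_1*\pi_2\quad\text{in the weak$^*$ topology.}
\end{equation}

\begin{Lemma}\label{l:measure}
The densities of the measures $\pi^{(n)}$ tend to zero in measure on $E$.
\end{Lemma}

\begin{proof}
Let $a\in L^\infty(Y)$. For every $k$, one of the times $k$ and $k+n$ is at distance at least $n/2$ both from the other and from $0$. As $v_1$ and $v_2$ have mean zero, Lemma~\ref{l:isolated} yields
\begin{equation}\label{e:flat}
\sup_{k\in\Z}|\langle R^kv^{(n)},a\rangle|\to0\quad(n\to\infty).
\end{equation}

Let $c\in L^2(Z)$ satisfy $\sigma_c\le\Leb$. For the operator $U=R\times S$, the measure $\sigma_{v^{(n)}\ot w^{(n)},\,a\ot c}$ has Fourier coefficients
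\[
\langle R^kv^{(n)},a\rangle\,\langle S^kw^{(n)},c\rangle.
\]
By \eqref{e:flat} and \eqref{e:bessel}, their $\ell^2$-norm tends to zero. So the measure tends to zero in total variation. By linearity and \eqref{e:cs}, the same is true of $\sigma_{v^{(n)}\ot w^{(n)},\,G}$ for every $G\in L^2(Y)\ot\Hac(S)$.

Each $\xi_i$ has mean zero. So \eqref{e:host}, applied in the coordinate $Z$, shows that $\Phi_\la^*\xi_i\in L^2(Y)\ot\Hac(S)$. Hence
\[
\sigma_{g_n,\xi_i}=\sigma_{v^{(n)}\ot w^{(n)},\,\Phi_\la^*\xi_i}\to0
\]
in total variation. By \eqref{e:fibre}, the density of $\sigma_{g_n}$ tends to zero in measure on $E$.

Let $p_n$ be the density of the absolutely continuous part of $\sigma_{f^{(n)}}$. By \eqref{e:cs},
\[
\Big|\frac{d\pi^{(n)}}{d\theta}\Big|^2\le p_n\,\frac{d\sigma_{g_n}}{d\theta}.
\]
Since $\int p_n\,d\theta\le1$, the claim follows.
\end{proof}

\begin{Lemma}\label{l:unif}
For each $\delta>0$ there is $\eta>0$ such that, for all large $n$, we have $|\pi^{(n)}|(B)\le\delta$ whenever $\Leb(B)\le\eta$.
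\end{Lemma}

\begin{proof}
Let $\sigma^{(n)}$ be the spectral measure of $v_1\cdot R^nv_2$. It has mass at most $1$, it dominates $\sigma_{v^{(n)}}$, and
\[
\widehat{\sigma^{(n)}}(k)=\int R^kv_1\cdot R^{k+n}v_2\cdot v_1\cdot R^nv_2\,d\nu.
\]
Let $\vep$ be given by Proposition~\ref{p:ui}. By Lemma~\ref{l:isolated}, there is $L$ such that this integral has modulus at most $\vep$ as soon as $n$, $|k|$ and $|k-n|$ are all at least $L$. So for $n\ge L$, Proposition~\ref{p:ui} applies with $N=4L$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:mix}}

By Lemmas~\ref{l:measure} and~\ref{l:unif}, $|\pi^{(n)}|(E)\to0$.

Fix $\delta>0$ and take $\eta$ from Lemma~\ref{l:unif}. By Lusin's theorem, there is a continuous function $\chi:\T\to[0,1]$ which equals $1_E$ outside a set $B$ with $\Leb(B)\le\eta$ and $|\pi_1*\pi_2|(B)\le\delta$. Using \eqref{e:conv}, we get
\[
|(\pi_1*\pi_2)(E)|\le\delta+\limsup_{n\to\infty}\Big|\int\chi\,d\pi^{(n)}\Big|\le2\delta.
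\]
Thus $(\pi_1*\pi_2)(E)=0$. By homogeneity this holds for all bounded $f_1,f_2$. So \eqref{e:abs} gives
\[
(|\pi_1|*|\pi_2|)(E)=0.
\]

As $\la$ is not the product measure, we can fix $f_1,v_1,w_1$ with $\pi_1\ne0$. Apply \eqref{e:arc} with $\sigma=|\pi_1|$. We find an open arc $I\not\ni0$ such that
\[
|\pi_{f,v\ot w}|(I)=0
\]
for all bounded $f$ and all bounded real $v,w$ of mean zero. If instead $v$ or $w$ is constant, then $\pi_{f,v\ot w}$ is carried by $\{0\}$, by pairwise independence. By linearity and density, $|\pi_{f,F}|(I)=0$ for all $F\in L^2(V)$. This contradicts Lemma~\ref{l:gap}(ii). \qed

\section{Spectra which force the PID property}

\subsection{Proof of Theorem A}\label{ss:A}

(i) $\Rightarrow$ (ii). Both weak mixing and condition (i) are spectral, so it is enough to show that $T$ itself has the PID property. If $T$ is mixing, use Proposition~\ref{p:mix}. If it is not, the factor given by Theorem~B is non-trivial, and Proposition~\ref{p:nonmix} applies.

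(ii) $\Rightarrow$ (i). Assume that $T$ has a countable Lebesgue component. Let $T_0$ be the shift on $K:=(\Z/2\Z)^\Z$ with Haar measure. On $L^2(X)\ot L^2_0(K)$, the automorphism $T\times T_0$ has countable Lebesgue spectrum. Hence $T\times T_0$ is spectrally isomorphic to $T$.

Now take the product of $\mu^{\ot3}$ with the Haar measure of the group
\[
\{(k_1,k_2,k_3)\in K^3:k_1+k_2+k_3=0\}.
\]
This is a pairwise independent self-joining of $T\times T_0$ which is not the product measure. \qed

\begin{Remark}
Theorem~A does not extend to all countable abelian groups. The multiplicative group $\mathbb Q^*$ acts on the compact dual of $\mathbb Q$, and it permutes the non-trivial characters simply transitively. So it acts on $L^2_0$ by the regular representation, which has multiplicity one. Yet the Haar measure of $\{x+y+z=0\}$ is a pairwise independent self-joining. This action is mixing, but not mixing of all orders.
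\end{Remark}

\subsection{Proofs of the corollaries}\label{ss:cor}

\begin{proof}[Proof of Corollary C]
(i) Every joining of $T$ with $R\times S$ is a triangle over $T$, so Theorem~A applies.

(ii) We use induction on $r$. Let $r\ge3$ and, say, $T_1\in\mathcal H$. By the inductive hypothesis, any $r-1$ coordinates are independent. So we have a triangle over $T_1$ with $R=T_2$ and $S=T_3\times\ldots\times T_r$. By Theorem~A, it is the product measure.

(iii) Consider the images of $\mu$ under the maps $x\mapsto(T^{n_1(j)}x,\ldots,T^{n_r(j)}x)$. They lie in the compact space of self-joinings of order $r$. Every limit point is pairwise independent, so it equals $\mu^{\ot r}$ by (ii).
\end{proof}

\begin{proof}[Proof of Corollary D]
We may assume that $f$ is bounded and real. Let $\mu=\int\mu_x\,d\mu(x)$ be the ergodic decomposition, and let $Q$ be given by Lemma~\ref{l:box}.

The measures $\mu_{x_1}\ot\mu_{x_2}\ot\mu_{x_3}$ are almost all ergodic, so they are the ergodic components of $\mu^{\ot3}$. By Lemma~\ref{l:box}(a), almost every ergodic component of $Q$ is therefore a joining of four typical components of $\mu$, in which any three coordinates are independent. By Corollary~C(ii), it is their product.

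Since $\int f\,d\mu_x=0$ for almost every $x$, we get $\int f^{\ot4}\,dQ=0$. By Lemma~\ref{l:box}(b), $\EE_\la[f\,|\,Y\times Z]=0$.
\end{proof}

\begin{Remark}
Weak mixing of the components is needed in Corollary~D. The components of $(x,y)\mapsto(x,x+y)$ on $\T^2$ have discrete spectrum. However, the conclusion fails for $f(x,y)=e^{2\pi iy}$ and the Haar measure on the triples of points of $\T^2$ with sum zero.
\end{Remark}

\begin{proof}[Proof of Corollary E]
Let $\la$ be a limit point, along $(N_k)$, of the empirical measures of the point $(\bfu,y,z)$. Its first marginal is a Furstenberg system of $\bfu$. By \cite[Theorem~A]{GLR}, an automorphism in which almost all pairs of ergodic components are disjoint is disjoint from every ergodic automorphism. So $\la$ is pairwise independent. Corollary~D with $f=\pi_0$ gives $\int\pi_0\ot F\,d\la=0$.
\end{proof}

\section{A uniform version of Host's theorem}\label{s:ui}

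We prove Proposition~\ref{p:ui}. The idea is that concentration on a small set forces three small level sets of spectral densities to contain many solutions of $\theta+\phi+\psi=0$. This in turn produces many large Fourier coefficients of $\sigma$.

We may assume that $\delta<1$. Set
\[
K:=\Big(\frac{24}\delta\Big)^2,\quad c:=\Big(\frac\delta7\Big)^4,\quad\vep:=\frac{c^2}{8K^{12}},\quad L:=\frac{2K^9N}{c\,\vep},\quad\eta:=\frac{\delta^2}{16L}.
\]
Let $\tau$ be the measure on $\Pi$ given by \eqref{e:tau}. By \eqref{e:host}, it does not change when $f$, $v$ and $w$ are replaced in turn by their absolutely continuous parts. After this replacement, let $p(\theta)$, $q(\phi)$ and $r(\psi)$ be the three spectral densities. Each has integral at most $1$, and $q\cdot\Leb\le\sigma$. Below, integrals over subsets of $\Pi$ are taken with respect to Haar measure.

Suppose, for a contradiction, that $\Leb(B)\le\eta$ and $|\tau|(\{\theta\in B\})>\delta$.

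\subsection{Reduction to a single level}

By \eqref{e:three},
\[
|\tau|(\{p\ge Kq\})^2\le\int_{\{p\ge Kq\}}qr\le\frac1K\int_\Pi pr\le\frac1K.
\]
The same bound holds for the five sets obtained by permuting $p,q,r$. Together, these six sets have $|\tau|$-measure at most $\delta/4$. Similarly,
\[
|\tau|(\{\theta\in B,\ p\le L\})^2\le\int_{\{\theta\in B,\ p\le L\}}pq\le L\eta=\Big(\frac\delta4\Big)^2.
\]
So there is a set $A$ with $|\tau|(A)\ge\delta/2$ on which $p>L$ and all ratios between $p$, $q$ and $r$ are smaller than $K$.

For $j\in\Z$, let $P_j,Q_j,R_j\subset\T$ be the sets on which $p,q,r$, respectively, take values in $(K^{j-1},K^{j+2}]$. Put
\begin{gather*}
\alpha_j:=\int_{P_j}p,\qquad\beta_j:=\int_{Q_j}q,\qquad\gamma_j:=\int_{R_j}r,\\
D_j:=\Pi\cap(P_j\times Q_j\times R_j),\qquad I_j:=\int_{D_j}qr\le\beta_j\gamma_j.
\end{gather*}
Each of the sums $\sum\alpha_j$, $\sum\beta_j$, $\sum\gamma_j$ is at most $3$.

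A point of $A$ with $K^j<p\le K^{j+1}$ lies in $D_j$. So $A$ is covered by the sets $D_j$ with $K^{j+1}>L$. Summing over these $j$, and using \eqref{e:three} and H\"older's inequality, we get
\[
\frac\delta2\le\sum_j\alpha_j^{1/2}I_j^{1/2}\le\sup_jI_j^{1/4}\cdot\sum_j\alpha_j^{1/2}\beta_j^{1/4}\gamma_j^{1/4}\le3\sup_jI_j^{1/4}.
\]
Hence there is $j$ such that
\begin{equation}\label{e:level}
I_j\ge c\qquad\text{and}\qquad M:=K^{j+2}>L.
\end{equation}

\subsection{Counting large Fourier coefficients}

Let $h_1:=M1_{P_j}$, $h_2:=M1_{Q_j}$ and $h_3:=M1_{R_j}$. These functions are bounded by $K^3p$, $K^3q$ and $K^3r$, respectively. Therefore $\|h_i\|_1\le K^3$ and $\|h_i\|_2^2\le K^3M$. Since $qr\le M^2$ on $D_j$, \eqref{e:level} gives
\[
cM\le\int_\Pi h_1(\theta)h_2(\phi)h_3(\psi)=\sum_{k\in\Z}\widehat h_1(k)\,\widehat h_2(k)\,\widehat h_3(k).
\]
Consider the finite set
\[
\Gamma:=\Big\{k\in\Z:|\widehat h_2(k)|>\frac c{2K^3}\Big\}.
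\]
By the Cauchy--Schwarz inequality, the terms with $k\notin\Gamma$ contribute at most $cM/2$. Each remaining term has modulus at most $K^9$. Thus
\begin{equation}\label{e:many}
|\Gamma|\ge\frac{cM}{2K^9}>\frac N\vep.
\end{equation}

Choose numbers $\zeta_k$ of modulus $1$ with $\zeta_k\widehat h_2(k)=|\widehat h_2(k)|$, and put
\[
\Delta(\phi):=\sum_{k\in\Gamma}\zeta_ke^{2\pi ik\phi}.
\]
As $h_2\cdot\Leb\le K^3\sigma$ and $\sigma(\T)\le1$,
\[
\frac c{2K^3}|\Gamma|\le\int_\T h_2\,|\Delta|\,d\phi\le K^3\Big(\int_\T|\Delta|^2\,d\sigma\Big)^{1/2}.
\]
We square this and use the definition of $\vep$ and the hypothesis on $\sigma$:
\[
2\vep|\Gamma|^2\le\sum_{k,k'\in\Gamma}|\widehat\sigma(k-k')|\le N|\Gamma|+\vep|\Gamma|^2.
\]
So $|\Gamma|\le N/\vep$, which contradicts \eqref{e:many}.

It follows that $|\pi_{f,v\ot w}|(B)\le|\tau|(\{\theta\in B\})\le\delta$, and Proposition~\ref{p:ui} is proved. \qed

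\end{document}
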